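\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
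\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{A Nonlinear Stability Analysis of Solitary Half-Wave Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a traveling solitary wave of the energy-critical half-wave maps equation, on the line or on the circle, is orbitally stable if and only if its degree is one. In degree one, we construct a conserved functional that is equivalent to the squared distance from the orbit on the whole energy space. In higher degree, suitable smooth perturbations of size $\eps$ move a fixed amount of energy to frequencies above $\eps^{-2}$ in a time of order $1/\eps$, and leave a neighborhood of all solitary waves. We also prove that multi-solitons with distinct velocities are orbitally stable in $H^{1/2}(\R)$, with a Lipschitz bound.
\end{abstract}

\tableofcontents

\section{Introduction}

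This paper determines which solitary waves of the half-wave maps equation
\begin{equation}\label{HWM}\tag{HWM}
 \partial_t u=u\times|D|u
\end{equation}
are nonlinearly stable. The unknown $u(t,x)$ takes values in $\Sph\subset\R^3$, the variable $x$ ranges over $\Omega=\R$ or $\Omega=\T=\R/2\pi\mathbb Z$, and $|D|=(-\partial_x^2)^{1/2}$. The equation was introduced in \cite{ZS,LS} and is a continuum model for the classical Haldane--Shastry spin chain; see \cite{Len} for a survey. It is critical with respect to the conserved energy
\[
 [u]^2:=\frac1{2\pi}\int_\Omega u\cdot|D|u\,dx,
\]
and we write $\cE:=\{u:\Omega\to\Sph:[u]<\infty\}$ for the energy space.

Let $|v|<1$, and let $B$ be a Blaschke product of finite degree $m\ge1$, in the upper half-plane if $\Omega=\R$ and in the variable $z=e^{ix}$ if $\Omega=\T$. Then \eqref{HWM} has the solution $q_{v,B}(x-vt)$, where
\[
 q_{v,B}:=(s\re B,\,-s\im B,\,v),\qquad s:=\sqrt{1-v^2},\qquad [q_{v,B}]^2=ms^2.
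\]
Lenzmann and Schikorra \cite{LS} proved that, up to rotations, these are all the nonconstant traveling waves of finite energy on $\R$. To our knowledge, their nonlinear stability has remained open for every $v$ and $m$. The energy alone does not decide the question: loops in $\Sph$ carry no topological charge, and there are waves of arbitrarily small energy.

Following Arnold's method \cite{Arn}, we correct the energy by a second conserved quantity. Let $\Gamma_u$ be the Hankel operator whose symbol is the Pauli matrix of $u$. Its Hilbert--Schmidt norm is $[u]$, and its singular values are conserved thanks to the Lax pair of G\'erard and Lenzmann \cite{GL18}. We set
\[
 \cL[u]:=[u]^2-2s\|\Gamma_u\|_\op+s^2.
\]
If $\mathsf M_v$ denotes the set of all rotations of the profiles $q_{v,B}$ of degree one, our basic inequality reads
\[
 \frac1{25}\inf_{p\in\mathsf M_v}[u-p]^2\le\cL[u]\le\inf_{p\in\mathsf M_v}[u-p]^2 .
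\]
It holds for every $u\in\cE$ and every $|v|<1$. On $\R$, the set $\mathsf M_v$ is a single orbit of the symmetry group, and stability follows at once. On $\T$, there is no dilation symmetry, and we use the conserved mean of $u$ to control the width of the wave.

For $m\ge2$, the velocity $v$ is a multiple eigenvalue of the Lax operator. We split it by a perturbation of size $\eps$. After a time of order $1/\eps$, a pole of the solution comes within $O(\eps^2)$ of $\Omega$, and the bubble that it forms is tilted against the rest of the wave by an angle of order one. This proves instability.

\subsection{Overview of Our Results}

G\'erard and Lenzmann \cite{GL26a,GL26b} constructed a global continuous flow for \eqref{HWM} on $\cE$, on both domains. The word \emph{solution} always refers to this flow.

\paragraph{Solitary waves.}
Fix $q=q_{v,B}$ of degree $m$. Its orbit under the symmetries of \eqref{HWM} is
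\[
 \mathsf S:=
 \begin{cases}
 \{Rq(\lambda(\cdot-y)):R\in SO(3),\ \lambda>0,\ y\in\R\},&\Omega=\R,\\
 \{Rq(\cdot-y):R\in SO(3),\ y\in\T\},&\Omega=\T.
 \end{cases}
\]
We measure $\dist(u,\mathsf S)$ in the scale-invariant seminorm $[\,\cdot\,]$ on $\R$, and in the full $H^{1/2}$-norm on $\T$. Let $\mathsf W$ consist of the constant maps and the rotations of all profiles, of every velocity and every degree.

\begin{theorema}\label{thmA}
Let $\Omega=\R$ or $\T$, and $|v|<1$.
\begin{enumerate}
\item If $m=1$, then for every $u_0\in\cE$ the solution satisfies
\[
 C^{-1}\dist(u_0,\mathsf S)\le\dist(u(t),\mathsf S)\le C\dist(u_0,\mathsf S),\qquad t\in\R.
\]
On $\R$ one can take $C=5$. On $\T$ the constant depends only on $q$.

\item If $m\ge2$, there are $\eta,\tau_*>0$ with the following property. For all small $\eps>0$ there are smooth data $u_0^\eps$, with $\|u^\eps_0-q\|_{H^n}\le C_n\eps$ for every $n$, whose solutions satisfy, at $t_\eps=\tau_*/\eps$,
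\[
 \inf_{p\in\mathsf W}[u^\eps(t_\eps)-p]\ge\eta,\qquad
 \|u^\eps(t_\eps)\|_{\dot H^\sigma}\ge\eta\,\eps^{1-2\sigma}\quad(\sigma>1/2).
\]
\end{enumerate}
\end{theorema}

Theorem \ref{thmA} combines Theorems \ref{thm:line}, \ref{thm:circle}, and \ref{thm:unstable}. Since the second part concerns all of $\mathsf W$, stability cannot be restored by modulating the velocity or the zeros of $B$. Proposition \ref{prop:time} shows that the time scale $1/\eps$ is optimal.

\paragraph{Multi-solitons.}
Let $\Omega=\R$. An \emph{$N$-soliton with distinct velocities} is a rational map $u_*\in\cE$ whose Lax operator has exactly $N$ eigenvalues $v_1<\dots<v_N$ in $(-1,1)$, all simple. As $t\to\pm\infty$, its solution resolves into $N$ waves of degree one with these velocities \cite{GL25}. Let $\mathsf N=\{u_y:y\in\R^N\}$ be the family obtained from $u_*$ by shifting the $N$ position parameters; see \eqref{eq:family}. We measure $\dist(u,\mathsf N)$ in the full $H^{1/2}(\R)$-norm.

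\begin{theorema}\label{thmB}
There are $\delta,C>0$, depending only on $u_*$, such that for every $u_0\in\cE$ with $\dist(u_0,\mathsf N)<\delta$ the solution satisfies
\[
 C^{-1}\dist(u_0,\mathsf N)\le\dist(u(t),\mathsf N)\le C\dist(u_0,\mathsf N),\qquad t\in\R.
\]
\end{theorema}

The solitons need not be separated, so the estimate holds through collisions. For $N=1$, it shows that rotations and dilations can be removed from the orbit when the perturbation is small in $H^{1/2}(\R)$.

\subsection{Contribution and Related Results}

\paragraph{Solitary half-wave maps.}
The spectrum of the linearization was analyzed in \cite{LS} when $v=0$ and the zeros of $B$ coincide. Multi-solitons were constructed by pole ansatzes in \cite{BKL,Mat}. Global existence for rational data on $\R$ was proved in \cite{GL25} by means of an explicit formula. The flow was extended to $\cE$ in \cite{GL26a} on $\T$, where solutions are almost periodic, and in \cite{GL26b} on $\R$. Soliton resolution holds on $\R$ for all data that differ from a constant by an $H^{1/2}$-function \cite{GL26b}; see also \cite{TT} for the case of simple spectrum.

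These theorems describe each solution separately. Orbital stability asks for a bound that is uniform in both time and the datum, and Theorem \ref{thmA} shows that such a bound can fail at intermediate times. We use the flow, the Lax evolution, and the explicit formulas of \cite{GL25,GL26a,GL26b}, as collected in Theorem \ref{thm:GL}.

\paragraph{Conservation laws and stability.}
Aiki and Higaki \cite{AH} proved a global two-sided comparison between a conserved functional and the orbital distance for circular vortex filaments. We pass from such a comparison to a two-sided orbital estimate in the same way. Spectral invariants have long been used to prove the stability of multi-solitons; see \cite{MS,KV} for the KdV equation.

\paragraph{Hankel operators and instability.}
The closest precedent is the cubic Szeg\H{o} equation. G\'erard and Grellier \cite{GG10,GG12} proved on $\T$ that its ground states are stable and that its non-minimal traveling waves are unstable, and Pocovnicu \cite{Poc} proved stability on $\R$. Growth of the $H^\sigma$-norm to $\eps^{1-2\sigma}$ in time $1/\eps$ also occurs there \cite{GG10}. Our splitting of the eigenvalue uses one of Sarason's rank-one truncated Toeplitz operators \cite{Sar}.

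\paragraph{Quantitative rigidity.}
Our lower bound for $\cL$ is an analogue of the rigidity estimates in degree one for harmonic maps \cite{BMS} and for circle-valued half-harmonic maps \cite{DSW}, with $\|\Gamma_u\|_\op$ in place of the topological degree. It is also related to the approximation of Hankel operators by Hankel operators of rank one \cite{AAK,KPP}. We give a direct proof based on Hersch's conformal normalization \cite{Her}.

\bigskip

Section \ref{sec:waves} treats solitary waves and Section \ref{sec:multi} treats multi-solitons. Section \ref{sec:appl} bounds the lifetime of the unstable waves from below.

\subsection*{Notation}

\begin{itemize}
\item On both domains, $\langle f,g\rangle:=\frac1{2\pi}\int_\Omega g^*f\,dx$, and $\|f\|$ is the associated norm. We put $\|u\|_{\dot H^\sigma}:=\||D|^\sigma u\|$ and $\|u\|_{H^{1/2}}^2:=\|u\|^2+[u]^2$. Fourier coefficients on $\T$ are written $\hat f_n$.

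\item $\Pi$ is the projection onto the Hardy space $L^2_+$ of nonnegative frequencies, $\cH:=L^2_+(\Omega;\C^2)$, and $e_1,e_2$ is the standard basis of $\C^2$. The operator $f\otimes g$ maps $h$ to $\langle h,g\rangle f$.

\item The matrix of an $\R^3$-valued map $u$ is
\[
 U:=\begin{pmatrix}u_3&u_1-iu_2\\u_1+iu_2&-u_3\end{pmatrix},\qquad U^2=|u|^2I.
\]
Rotations of $u$ correspond to conjugations of $U$ by constant unitary matrices. \emph{Rational} means rational in $x$ on $\R$, and in $z=e^{ix}$ on $\T$.

\item Positive constants $c,C$ may depend on the fixed wave or multi-soliton.
\end{itemize}

\section{Solitary Waves}\label{sec:waves}

For a bounded map $u:\Omega\to\R^3$, the Toeplitz and Hankel operators are
\[
 T_u:=\Pi U:\cH\to\cH,\qquad \Gamma_u:=\Pi U:\cH^\perp\to\cH .
\]
On $\T$, in the bases $(z^j)_{j\ge0}$ and $(z^{-k-1})_{k\ge0}$, they have the block matrices $(\hat U_{j-k})$ and $(\hat U_{j+k+1})$. Let $\phi$ be a conformal map of the disk or the half-plane onto the disk. Then $f\mapsto\sqrt{\phi'}\,f\circ\phi$ is unitary, commutes with $\Pi$, and conjugates $T_u,\Gamma_u$ to $T_{u\circ\phi},\Gamma_{u\circ\phi}$. Also $[u\circ\phi]=[u]$. We refer to these facts as conformal invariance. The block matrix of $\Gamma_u$ and the relation $U^2=I$ give
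\begin{equation}\label{eq:HS}
 \|\Gamma_u\|_\HS=[u],\qquad\text{and}\qquad \Gamma_u\Gamma_u^*=I-T_u^2\quad\text{if }u\in\cE.
\end{equation}
In particular, for $u\in\cE$ the spectrum of $T_u$ in $(-1,1)$ is discrete.

For rational $f\in L^2_+$, scalar or vector valued, put
\[
 \ell f:=\lim_{x\to\infty}xf(x),\quad Xf:=xf-\ell f\quad\text{on }\R,\qquad
 \ell f:=\hat f_0,\quad Xf:=\bar z(f-\ell f)\quad\text{on }\T.
\]
On $\T$, this defines $X$ on all of $L^2_+$; it is the backward shift. We have
\begin{equation}\label{eq:diss}
 \langle Xf,g\rangle-\langle f,Xg\rangle=-i(\ell g)^*\ell f\quad\text{on }\R,\qquad
 \|Xf\|^2=\|f\|^2-|\ell f|^2\quad\text{on }\T,
\end{equation}
where the first identity follows from $\mathrm{p.v.}\!\int f\,dx=-i\pi\ell f$.

If $u\in\cE$ is rational, then $\cK_u:=\Ran\Gamma_u$ is a finite-dimensional space of rational functions, by Kronecker's theorem. By \eqref{eq:HS}, it is spanned by the eigenfunctions of $T_u$ with eigenvalues in $(-1,1)$. It is also invariant under $X$. On $\T$, this follows from $X\Gamma_uf=\Gamma_u(\bar zf)$. On $\R$, let $U_\infty:=\lim_{x\to\infty}U$ and $Y_u:=\Pi(U-U_\infty)$. Then $\Gamma_u(\xi/(x-\mu))=(X-\mu)^{-1}Y_u\xi$ for $\xi\in\C^2$ and $\im\mu>0$. Thus $\cK_u$ is the smallest $X$-invariant space containing the columns of $Y_u$.

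The next statement is taken from \cite[Theorems 2.1, 2.2 and Section 3]{GL26a} and \cite[Theorems 1.1--1.3]{GL26b}. The operators there act on matrices column by column, and we state the result for one column.

\begin{theorem}[G\'erard--Lenzmann]\label{thm:GL}
Rational maps are dense in $\cE$ and generate global smooth solutions that remain rational. This flow extends uniquely to a continuous flow of weak solutions on $\cE$. On $\R$, density and continuity also hold in $\cE\cap(\Sph+H^{1/2})$, and the constant at infinity is preserved. Moreover:
\begin{enumerate}[(i)]
\item $T_{u(t)}=\cU(t)T_{u_0}\cU(t)^*$ for a unitary operator $\cU(t)$ on $\cH$. On $\T$, the mean of $u(t)$ is conserved.
\item If $u_0$ is rational and $g\in\cK_{u_0}$, then
\[
 \cU(t)g=
 \begin{cases}
 \ell\big((x-A(t))^{-1}g\big),\quad A(t):=(X+tT_{u_0})|_{\cK_{u_0}},&\Omega=\R,\\[1mm]
 \ell\big((1-zA(t))^{-1}g\big),\quad A(t):=e^{-itT_{u_0}}X|_{\cK_{u_0}},&\Omega=\T.
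 \end{cases}
\]
Here $x$ or $z$ is the point at which $\cU(t)g$ is evaluated.
\end{enumerate}
\end{theorem}

\subsection{Variational Setting for Solitary Waves}

Fix $v\in(-1,1)$ and $s=\sqrt{1-v^2}$.

\subsubsection*{Function Spaces}

The model space $K_B:=L^2_+\ominus BL^2_+$ consists of the rational functions with the same denominator as $B$ and a numerator of degree less than $m$. It satisfies $\Pi(\bar BK_B)=0$. The matrix of $q=q_{v,B}$ is
$\left(\begin{smallmatrix}v&sB\\s\bar B&-v\end{smallmatrix}\right)$, so that $\Gamma_qf=s\Pi(Bf_2)e_1$. Consequently,
\begin{equation}\label{eq:wave}
 \cK_q=K_Be_1,\qquad (T_q-v)\Gamma_q=0,
\end{equation}
and $\Gamma_q$ has $m$ nonzero singular values, all equal to $s$.

\subsubsection*{Lyapunov Functionals}

For $u\in\cE$, define
\[
 \cL[u]:=[u]^2-2s\|\Gamma_u\|_\op+s^2,\qquad \cF[u]:=\|(T_u-v)\Gamma_u\|_\HS^2.
\]
The vanishing of $\cF$ characterizes waves of velocity $v$ \cite[Theorem 1.4]{GL26b}. On $\T$, we also use the seminorm
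\[
 \cG[u]:=\Big(\sum_{n\ne0}(|n|-1)|\hat u_n|^2\Big)^{1/2}\le[u].
\]

\begin{lemma}\label{lem:cons}
The quantities $[u]$, $\cL[u]$, $\cF[u]$, and $\cG[u]$ are constant along solutions.
\end{lemma}

\begin{proof}
By \eqref{eq:HS} and $|u|=1$,
\begin{gather*}
 [u]^2=\Tr(I-T_u^2),\qquad \|\Gamma_u\|_\op^2=\|I-T_u^2\|_\op,\\
 \cF[u]=\Tr\big((T_u-v)^2(I-T_u^2)\big),\qquad \cG[u]^2=[u]^2-1+|\hat u_0|^2 .
\end{gather*}
Apply Theorem \ref{thm:GL}\,(i).
\end{proof}

\begin{lemma}\label{lem:F}
Let $p$ be a rotation of $q_{v,B}$. For $u\in\cE$ and bounded $w\in L^2(\Omega;\R^3)$,
\[
 \big|\cF[u]^{1/2}-\|T_{u-p}\Gamma_p\|_\HS\big|\le2[u-p],\qquad
 \|T_w\Gamma_p\|_\HS\le C_B\|w\|.
\]
If $\Omega=\T$ and $m=1$, one can take $C_B=2(1-|B(0)|)^{-1/2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:wave}, we have $(T_u-v)\Gamma_u=(T_u-v)\Gamma_{u-p}+T_{u-p}\Gamma_p$, which gives the first bound. If $(h_j)$ is an orthonormal basis of $K_B$, then $\|T_w\Gamma_p\|_\HS^2\le\|w\|^2\sum_j\|h_j\|_{L^\infty}^2$. For $m=1$ on $\T$, take $h_1=\sqrt{1-|b|^2}/(1-\bar bz)$, where $b$ is the zero of $B$ and $|b|=|B(0)|$.
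\end{proof}

\subsection{Stable Wave: The Case \texorpdfstring{$m=1$}{m=1} on the Line}

On either domain, let $\mathsf M_v:=\{Rq_{v,B}:R\in SO(3),\ \deg B=1\}$. On $\R$, a Blaschke product of degree one is obtained from $(x-i)/(x+i)$ by a translation, a dilation, and a unimodular factor. This factor acts as a rotation, so $\mathsf S=\mathsf M_v$.

\begin{theorem}\label{thm:line}
Let $\Omega=\R$ and $m=1$. For all $u_0\in\cE$ and $t\in\R$,
\[
 \tfrac15\dist(u_0,\mathsf S)\le\dist(u(t),\mathsf S)\le5\dist(u_0,\mathsf S).
\]
\end{theorem}

The theorem rests on a static inequality, which is valid on both domains.

\begin{proposition}\label{prop:main}
Let $u\in\cE$. Then $\cL[u]\le[u-p]^2$ for every $p\in\mathsf M_v$, and $[u-p]^2\le25\cL[u]$ for some $p\in\mathsf M_v$.
\end{proposition}

The main step is the following lemma.

\begin{lemma}\label{lem:hankel}
Let $\Omega=\T$ and $u\in\cE$. Let $f\in\cH$ and $g\in\cH^\perp$ be unit vectors with $\int_\T z|f|^2dx=0$. Then some $p\in\mathsf M_v$ satisfies
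\[
 [u-p]\le5\,\|\Gamma_u-sf\otimes g\|_\HS .
\]
\end{lemma}

\begin{proof}
Put $Z:=\Gamma_u-sf\otimes g$, $\delta:=\|Z\|_\HS$, $f_0:=\hat f_0$, and $g_0:=\hat g_{-1}$. Let $S$ be multiplication by $\bar z$ on $\cH^\perp$. The relation $X\Gamma_u=\Gamma_uS$ becomes
\[
 s\big((Xf)\otimes g-f\otimes(S^*g)\big)=ZS-XZ.
\]
By assumption, $\langle f,Xf\rangle=\langle zf,f\rangle=0$. The two operators on the left are therefore orthogonal for the Hilbert--Schmidt inner product, and
\[
 s^2\big((1-|f_0|^2)+(1-|g_0|^2)\big)=s^2\big(\|Xf\|^2+\|S^*g\|^2\big)\le4\delta^2.
\]
The corner block of $Z$ is $\hat U_1-sf_0g_0^*$. Since $\Tr\hat U_1=0$, we get $s^2|g_0^*f_0|^2\le2\delta^2$.

Choose an orthonormal basis $\xi,\xi'$ of $\C^2$ with $f_0=|f_0|\xi$ and $\xi'^*g_0\ge0$. The number $\mu:=|f_0|\,\xi'^*g_0\in[0,1]$ satisfies
\[
 \mu^2=|f_0|^2|g_0|^2-|g_0^*f_0|^2\ge1-6\delta^2/s^2.
\]
Let $p$ be the map with matrix $v(\xi\xi^*-\xi'\xi'^*)+s(z\,\xi\xi'^*+\bar z\,\xi'\xi^*)$. It is a rotation of $q_{v,z}$, and $\Gamma_p=s\,\xi\otimes(\bar z\xi')$. Hence
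\[
 \|\Gamma_p-sf\otimes g\|_\HS^2=2s^2(1-\mu)\le2s^2(1-\mu^2)\le12\delta^2 .
\]
By \eqref{eq:HS}, we obtain $[u-p]\le(1+\sqrt{12})\delta\le5\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By conformal invariance, we may take $\Omega=\T$. For unit vectors $f\in\cH$ and $g\in\cH^\perp$,
\[
 \|\Gamma_u-sf\otimes g\|_\HS^2=[u]^2-2s\re\langle\Gamma_ug,f\rangle+s^2\ge\cL[u].
\]
Every $\Gamma_p$ with $p\in\mathsf M_v$ has the form $sf\otimes g$, which proves the first assertion.

Since $\Gamma_u$ is compact, equality holds for some pair $f,g$. By Hersch's lemma \cite{Her}, every probability measure on the circle without atoms is pushed by some automorphism of the disk to a measure with barycenter zero. We apply this to $|f|^2dx/2\pi$ and transform $u,f,g$ accordingly. This preserves $\cL$, $[\,\cdot\,]$, and $\mathsf M_v$. Lemma \ref{lem:hankel} now gives the second assertion.
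\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:line}]
For any two times $t,t'$, Proposition \ref{prop:main} and Lemma \ref{lem:cons} give
\[
 \dist(u(t),\mathsf S)^2\le25\cL[u(t)]=25\cL[u(t')]\le25\dist(u(t'),\mathsf S)^2.\qedhere
\]
\end{proof}

\subsection{Stable Wave: The Case \texorpdfstring{$m=1$}{m=1} on the Circle}

Let $\Omega=\T$, $m=1$, and $a:=|B(0)|<1$. The orbit $\mathsf S$ is now the compact set of all $Rq_{v,B'}\in\mathsf M_v$ with $|B'(0)|=a$. The formula for $\cG^2$ in Lemma \ref{lem:cons} shows that $\cG[Rq_{v,B'}]=s|B'(0)|$ on $\mathsf M_v$. We therefore set
\[
 \cL_\T[u]:=\cL[u]+\cF[u]+(\cG[u]-sa)^2.
\]

\begin{theorem}\label{thm:circle}
There is $C=C(v,a)$ such that, for all $u_0\in\cE$ and $t\in\R$,
\[
 C^{-1}\dist(u_0,\mathsf S)\le\dist(u(t),\mathsf S)\le C\dist(u_0,\mathsf S).
\]
\end{theorem}

Since $\cL_\T$ is conserved, the theorem follows from the next proposition exactly as on the line.

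\begin{proposition}\label{prop:circle}
For all $u\in\cE$, we have $c\dist(u,\mathsf S)^2\le\cL_\T[u]\le C\dist(u,\mathsf S)^2$.
\end{proposition}

\begin{proof}
For $p\in\mathsf S$, both $\cL[u]^{1/2}$ and $|\cG[u]-sa|$ are at most $[u-p]$. Lemma \ref{lem:F} gives $\cF[u]^{1/2}\le C\|u-p\|_{H^{1/2}}$. This proves the upper bound.

For the lower bound, put $\delta:=\cL_\T[u]^{1/2}$. Proposition \ref{prop:main} provides $p=Rq_{v,B'}\in\mathsf M_v$ with $[u-p]\le5\delta$. If $\delta\ge s(1-a)/12$, then
\[
 \dist(u,\mathsf S)\le2+[u]+s\le4+5\delta\le C\delta.
\]
Assume instead that $\delta<s(1-a)/12$. We have
\[
 s\big||B'(0)|-a\big|\le\cG[u-p]+|\cG[u]-sa|\le6\delta,
\]
so $|B'(0)|\le(1+a)/2$. Moving the zero of $B'$ radially to modulus $a$ shows that $\dist(p,\mathsf S)\le C\delta$.

It remains to estimate the mean $b\in\R^3$ of $u-p$. The operator $T_b$ is $|b|$ times a unitary operator, and $\|u-p-b\|\le[u-p]$. Lemma \ref{lem:F} therefore yields
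\[
 s|b|=\|T_b\Gamma_p\|_\HS\le\|T_{u-p}\Gamma_p\|_\HS+C[u-p]\le C\delta.
\]
Thus $\|u-p\|_{H^{1/2}}\le C\delta$.
\end{proof}

\subsection{Unstable Wave: The Case \texorpdfstring{$m\ge2$}{m>=2}}

Let $\Omega=\R$ or $\T$, and let $q=q_{v,B}$ have degree $m\ge2$.

\begin{theorem}\label{thm:unstable}
There are $\eps_0,\eta,\tau_*>0$ and rational data $u^\eps_0\in\cE$, $0<\eps<\eps_0$, with $\|u_0^\eps-q\|_{H^n}\le C_n\eps$ for every $n$, such that at $t_\eps=\tau_*/\eps$ the solutions satisfy
\begin{equation}\label{eq:unstable}
 \inf_{p\in\mathsf W}[u^\eps(t_\eps)-p]\ge\eta,\qquad
 \big[\mathbf 1_{|D|\ge\eps^{-2}}\,u^\eps(t_\eps)\big]\ge\eta.
\end{equation}
\end{theorem}

The function $B$ takes each unimodular value at $m$ distinct boundary points. After a rotation and a translation, we may thus assume that
\[
 B=1\quad\text{at }x=0\text{ and at }x=\tau,
\]
where $\tau>0$, and $\tau<2\pi$ on $\T$. This is the only place where $m\ge2$ is used. Put $\kappa:=(1-B)/x$ on $\R$ and $\kappa:=(1-B)/(1-z)$ on $\T$. Up to a constant factor, $\kappa$ is the reproducing kernel of $K_B$ at $x=0$. The orthogonal projection of $K_B$ onto $\C\kappa$ is therefore
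\[
 Ph=\frac{h|_{x=0}}{\kappa|_{x=0}}\,\kappa .
\]

The first lemma splits the eigenvalue $v$ in the direction of $P$.

\begin{lemma}\label{lem:pert}
There are $\alpha>0$ and, for small $\eps$, rational maps $q^\eps\in\cE$ and isomorphisms $J_\eps:K_B\to\cK_{q^\eps}$, with $q^0=q$ and $J_0h=he_1$, such that:
\begin{enumerate}[(i)]
\item Viewed on the circle, $q^\eps$ and $J_\eps h$ depend smoothly on $\eps$ in every $H^n(\T)$. Moreover, $\ell J_\eps$ and $J_\eps^{-1}XJ_\eps$ are smooth in $\eps$.
\item $J_\eps^{-1}T_{q^\eps}J_\eps=v-\eps s^2/2+\eps\alpha P+O(\eps^2)$.
\item If $\ell h=0$ and $h|_{x=0}\ne0$, then the second component of $\ell J_\eps h$ equals $\beta\eps+O(\eps^2)$ with $\beta\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Omega=\R$, we pass to the disk by a conformal map that sends $x=0$ to $z=1$, and we let $o\ne1$ be the image of $\infty$. Then $\ell$ becomes a nonzero multiple of evaluation at $o$, and $X$ becomes a linear combination of the identity and $h\mapsto(h-h(o))/(z-o)$. If $\Omega=\T$, the same description holds with $o=0$. In both cases, $\ell$ and $X$ are bounded from $H^2(\T)\cap L^2_+$ to $\C$ and $L^2$, respectively. We work on $\T$ from now on and regard all functions as functions of $z$.

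\emph{Step 1: identities in $K_B$.}
Write $h^\flat:=(h-h(1))/(z-1)=\sum_{n\ge1}X^nh$. If $h\in K_B$, then $h^\flat$ and $(zh)^\flat=h+h^\flat$ belong to $K_B$. On the circle,
\[
 \bar B\kappa F=F(1)\bar B\kappa+(1-\bar B)F^\flat,\qquad \bar\kappa=z\bar B\kappa .
\]
We take $F=h$ and $F=zh$, and use $\Pi(\bar BK_B)=0$, to obtain
\begin{equation}\label{eq:flat}
 \Pi(\bar B\kappa h)=h^\flat,\qquad \Pi(\bar\kappa h)=h+h^\flat .
\end{equation}
In particular, we recover an identity of Sarason \cite{Sar}:
\begin{equation}\label{eq:sarason}
 2\re\langle\bar B\kappa h,h\rangle=\sum_{j\ne k}\hat h_j\overline{\hat h_k}=|h(1)|^2-\|h\|^2 .
\end{equation}

\emph{Step 2: the perturbation.}
Let $\rho:=\sqrt{(1+v)/(1-v)}$, so that $s=2\rho/(1+\rho^2)$. Put
\[
 w:=\rho(B+\eps\kappa),\qquad \tilde w:=\rho(1+\eps z\kappa).
\]
Both functions are holomorphic near the closed disk, and $\tilde w=B\bar w$ on the circle. Let $q^\eps$ be the map with matrix
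\[
 Q^\eps:=\frac{2}{1+|w|^2}\binom w1(\bar w,\ 1)-I=\frac2{B+w\tilde w}\binom w1(\tilde w,\ B)-I .
\]
It is rational and $\Sph$-valued, with $q^0=q$ and $\partial_\eps q^\eps_3|_{\eps=0}=s^2\re(\bar B\kappa)$.

On the circle $B+w\tilde w=B(1+|w|^2)$, so this function has exactly $m$ zeros in the disk. If $f\in\cH$ and $\tilde wf_1+Bf_2$ vanishes at these zeros, with multiplicity, then $Q^\eps f\in\cH$, that is, $\Gamma_{q^\eps}^*f=0$. Hence $\dim\cK_{q^\eps}\le m$. Define
\[
 J_\eps h:=s^{-2}(I-T_{q^\eps}^2)(he_1)\in\cK_{q^\eps}.
\]
Since $J_0h=he_1$, this map is injective for small $\eps$, and so it is an isomorphism. Assertion (i) follows from this formula and the boundedness of $\ell$ and $X$ noted above.

\emph{Step 3: first-order terms.}
A dot denotes $\partial_\eps$ at $\eps=0$. Let $E_\eps:=J_\eps^{-1}T_{q^\eps}J_\eps$, so that $E_0=v$. Differentiating $T_{q^\eps}J_\eps=J_\eps E_\eps$ gives $T_{\dot q}J_0+(T_q-v)\dot J=J_0\dot E$. The range of $T_q-v$ is orthogonal to $K_Be_1$. Thus, by \eqref{eq:sarason},
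\[
 \langle\dot Eh,h\rangle=\langle\dot q_3h,h\rangle=\tfrac12s^2\big(|h(1)|^2-\|h\|^2\big).
\]
Since $|h(1)|^2=\|\kappa\|^2\langle Ph,h\rangle$, this proves (ii).

For scalar $\chi\in L^2_+$, multiplication by $Q^\eps$ fixes the column $(w,1)\chi$ and changes the sign of the column $(B,-\tilde w)\chi$. Both lie in $\ker\Gamma_{q^\eps}^*$, and so does their combination $(\eps\rho\kappa,1+\rho\tilde w)\chi$. Hence $g=J_\eps h$ satisfies
\[
 \Pi\big(\eps\rho\bar\kappa g_1+\overline{(1+\rho\tilde w)}\,g_2\big)=0 .
\]
Differentiating and using \eqref{eq:flat}, we find $\dot g_2=-\frac s2(h+h^\flat)$. If $h(o)=0$ and $h(1)\ne0$, then $\dot g_2(o)=sh(1)/(2(o-1))\ne0$. This proves (iii).
\end{proof}

We return to the original domain. On the time scale $1/\eps$, the operator $A(t)$ will be approximated by the following operator on $K_B$:
\[
 A_0:=X+\tau P\quad\text{on }\R,\qquad A_0:=e^{-i\tau P}X\quad\text{on }\T.
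\]
Put $d(\lambda):=-2\im\lambda$ on $\R$ and $d(\lambda):=1-|\lambda|^2$ on $\T$. By \eqref{eq:diss}, every eigenvector $g$ of $A_0$ or $A(t)$, with eigenvalue $\lambda$, satisfies
\begin{equation}\label{eq:depth}
 |\ell g|^2=d(\lambda)\|g\|^2 .
\end{equation}

\begin{lemma}\label{lem:limit}
$A_0$ has an algebraically simple eigenvalue $\lambda_0$ whose eigenvector $h_0$ satisfies $\ell h_0=0$ and $h_0|_{x=0}\ne0$. It also has an eigenvalue $\lambda_1$ with $d(\lambda_1)>0$.
\end{lemma}

\begin{proof}
The function $\kappa$ vanishes at $x=\tau$ and not at $x=0$. On $\R$, take $\lambda_0:=\tau$ and $h_0:=\kappa/(x-\tau)\in K_B$. Then $\ell h_0=0$, $Xh_0=\tau h_0+\kappa$, and $Ph_0=-\kappa/\tau$. Hence $A_0h_0=\lambda_0h_0$.

On $\T$, take $\lambda_0:=e^{-i\tau}$, $h_1:=\kappa/(1-\lambda_0z)$, and $h_0:=zh_1\in K_B$. Then $\ell h_0=0$ and $Ph_1=\kappa/(1-\lambda_0)$. Hence
\[
 A_0h_0=h_1+(\lambda_0-1)Ph_1=h_1-\kappa=\lambda_0h_0 .
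\]

Let $h$ be any eigenvector for $\lambda_0$. Then $\ell h=0$ by \eqref{eq:depth}. The eigenvalue equation now says that $(x-\tau)h$, respectively $(1-\lambda_0z)\bar zh$, lies in $\C\kappa$. So the eigenspace is $\C h_0$. There is no Jordan block, because $d(\lambda_0)=0$ and, by \eqref{eq:diss}, the operators $e^{-i\theta A_0}$ ($\theta\ge0$), respectively $A_0^n$ ($n\ge0$), are contractions.

Finally, the eigenvalues of $X$ on $K_B$ are the conjugates of the zeros of $B$. Thus $\im\Tr A_0<0$ on $\R$ and $|\det A_0|<1$ on $\T$, which gives $\lambda_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unstable}]
On $\T$, take $u_0^\eps=q^\eps$. On $\R$, take $u_0^\eps=R_\eps q^\eps$, where the rotation $R_\eps=I+O(\eps)$ maps $q^\eps(\infty)$ to $q(\infty)$. Lemma \ref{lem:pert}\,(i) gives $\|u_0^\eps-q\|_{H^n}\le C_n\eps$. Since \eqref{eq:unstable} is invariant under rotations, it suffices to prove it for the solution with datum $q^\eps$. Put $\tau_*:=\tau/\alpha$, and let $u$ be that solution at time $t_\eps=\tau_*/\eps$.

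\emph{Step 1: two eigenvectors.}
By Lemma \ref{lem:pert}\,(i) and (ii),
\[
 J_\eps^{-1}A(t_\eps)J_\eps=A_0+O(\eps),
\]
up to a real additive constant on $\R$ and a unimodular factor on $\T$. These scalars change neither the eigenvectors nor the values $d(\lambda)$. Since $\lambda_0$ is algebraically simple, $A(t_\eps)$ has an eigenvector $g=J_\eps(h_0+O(\eps))$; let $\lambda$ be its eigenvalue. The second component of $\ell J_\eps$ is $O(\eps)$ on $K_B$. Lemma \ref{lem:pert}\,(iii) and \eqref{eq:depth} therefore give
\[
 \ell g=\big(O(\eps),\ \beta\eps+O(\eps^2)\big),\qquad 0<d(\lambda)\le C\eps^2 .
\]
From $\lambda_1$ we obtain a unit eigenvector $g'$ of $A(t_\eps)$ whose eigenvalue satisfies $d(\lambda')\ge c$. By \eqref{eq:depth}, $|\ell g'|\ge c$, while the second component of $\ell g'$ is $O(\eps)$. Thus, for small $\eps$, the unit vectors $\xi:=\ell g/|\ell g|$ and $\xi':=\ell g'/|\ell g'|$ satisfy
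\begin{equation}\label{eq:angle}
 |\det(\xi,\xi')|\ge c .
\end{equation}

\emph{Step 2: the distance from $\mathsf W$.}
Let $\chi_\lambda$ be $(x-\lambda)^{-1}$ on $\R$ and $(1-\lambda z)^{-1}$ on $\T$, normalized in $L^2$. By Theorem \ref{thm:GL}, $\cU(t_\eps)$ maps $\cK_{q^\eps}$ onto $\cK_u$, and it sends $g,g'$ to nonzero multiples of $\chi_\lambda\xi$ and $\chi_{\lambda'}\xi'$. The nonzero singular values of $\Gamma_u$ are those of $\Gamma_{q^\eps}$, so they are at least $s/2$. Hence
\begin{equation}\label{eq:range}
 \chi_\lambda\xi=\Gamma_uf,\qquad\chi_{\lambda'}\xi'=\Gamma_uf',\qquad\|f\|,\|f'\|\le2/s .
\end{equation}
Let $p\in\mathsf W$. By \eqref{eq:wave}, $\Ran\Gamma_p\subset L^2_+\xi_0$ for some unit vector $\xi_0\in\C^2$. The distance from $\chi_\lambda\xi$ to $L^2_+\xi_0$ is $|\det(\xi,\xi_0)|$, and it is at most $\|\Gamma_{u-p}f\|\le2[u-p]/s$. The same holds for $\xi'$. Therefore
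\[
 |\det(\xi,\xi')|\le|\det(\xi,\xi_0)|+|\det(\xi',\xi_0)|\le\frac4s[u-p].
\]
Together with \eqref{eq:angle}, this is the first bound in \eqref{eq:unstable}.

\emph{Step 3: high frequencies.}
Let $n:=\lceil\eps^{-2}\rceil$, let $\Pi_n$ be the projection onto frequencies at least $n$, and let $u^{\rm hi}:=\mathbf 1_{|D|\ge\eps^{-2}}u$. The quantity $\|\Pi_n\chi_\lambda\|^2$ equals $e^{-nd(\lambda)}$ on $\R$ and $(1-d(\lambda))^n$ on $\T$. It is bounded below because $d(\lambda)\le C\eps^2$. Since $\Pi_n\Gamma_u=\Pi_n\Gamma_{u^{\rm hi}}$, \eqref{eq:range} gives $c\le2[u^{\rm hi}]/s$. This is the second bound.
\end{proof}

\section{Multi-Solitons}\label{sec:multi}

Throughout this section, $\Omega=\R$, and $u_*$ is a fixed $N$-soliton with distinct velocities $v_1,\dots,v_N$. All maps have the same limit $U_\infty$ at infinity as $u_*$.

\subsection{Variational Setting for Multi-Solitons}

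\subsubsection*{The Multi-Soliton Family}

Let $u\in\cE$ be rational, and let $(\varphi_j)$ be an orthonormal basis of $\cK_u$ made of eigenfunctions of $T_u$. Let $\Phi(x)$ be the matrix with columns $\varphi_j(x)$. Define constant matrices $\Lambda,A,L,M$ by
\[
 T_u\Phi=\Phi\Lambda,\qquad X\Phi=\Phi A,\qquad L:=\ell\Phi,\qquad M:=i(\Lambda L^*-L^*U_\infty).
\]
Thus $\Lambda$ is real and diagonal. We denote the columns of $L$ by $\gamma_j=\ell\varphi_j$. The next lemma is a matrix form of the commutator identities of \cite{GL25}.

\begin{lemma}\label{lem:matrix}
We have $Y_u=\Phi M$, $\Phi=L(x-A)^{-1}$, and
\begin{equation}\label{eq:CM}
 A-A^*=-iL^*L,\qquad A\Lambda-\Lambda A=ML .
\end{equation}
\end{lemma}

\begin{proof}
The formula for $\Phi$ restates $x\Phi-L=\Phi A$, and the formula for $A-A^*$ is \eqref{eq:diss}. For an integrable rational function $F$, the Cauchy integral gives $\ell\Pi F=\frac i{2\pi}\int F$ and $\Pi(xF)=X\Pi F$. We apply this to $F=(Y_u+Y_u^*)\Phi$ and use $\int Y_u\Phi=0$. The result is
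\[
 L\Lambda-U_\infty L=\frac i{2\pi}\int_\R Y_u^*\Phi\,dx,\qquad (XT_u-T_uX)\Phi=Y_uL .
\]
The columns of $Y_u$ lie in $\cK_u$, so the first identity means that $Y_u=\Phi M$. The second then gives $A\Lambda-\Lambda A=ML$.
\end{proof}

From now on, $\Lambda,A,L,M,\gamma_j$ refer to $u_*$, and primes mark the same objects for another map. For $y\in\R^N$, put
\begin{equation}\label{eq:family}
\begin{gathered}
 A_y:=A+\diag(y),\qquad G_y:=(x-A_y)^{-1},\qquad \Phi_y:=LG_y,\\
 U_y:=U_\infty+\Phi_yM+(\Phi_yM)^* .
\end{gathered}
\end{equation}
The relations \eqref{eq:CM} remain true for $A_y$. By Theorem \ref{thm:GL} and Lemma \ref{lem:matrix}, the solution with datum $u_*$ corresponds to $y=t(v_1,\dots,v_N)$.

\begin{lemma}\label{lem:family}
For all $y\in\R^N$:
\begin{enumerate}[(i)]
\item $\|G_y\|_{L^\infty}+\|G_y\|_{L^2}\le C$, with $C$ independent of $y$.
\item $U_y$ is the matrix of a rational map $u_y\in\cE$. The columns of $\Phi_y$ form an orthonormal basis of $\cK_{u_y}$, and $T_{u_y}\Phi_y=\Phi_y\Lambda$, $\ell\Phi_y=L$.
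\end{enumerate}
\end{lemma}

\begin{proof}
(i) We use a uniform version of the commutator argument that excludes real poles in \cite{GL25}. First, no $\gamma_j$ vanishes. Otherwise, by \eqref{eq:CM} and the simplicity of the eigenvalues, the $j$-th column of $A$ would vanish off the diagonal. This would give $(x-A_{jj})\varphi_j=0$, which is absurd.

Suppose that $A_{y_n}g_n\to0$ for some $y_n\in\R^N$ and bounded $g_n\in\C^N$. The first relation in \eqref{eq:CM} gives $Lg_n\to0$, and the second then gives $A_{y_n}\Lambda g_n\to0$. By induction, $L\Lambda^kg_n\to0$ for all $k\ge0$. Since the $v_j$ are distinct and $\gamma_j\ne0$, it follows that $g_n\to0$. Hence $A_y^{-1}$ is bounded uniformly in $y$. A real number $x$ can be absorbed into $y$, so $G_y$ is uniformly bounded as well. If $\min_j|x-y_j|\ge2\|A\|_\op$, a Neumann series gives $\|G_y(x)\|_\op\le2/\min_j|x-y_j|$. This yields the $L^2$-bound.

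(ii) We drop the index $y$ and put $Y:=LGM$ and $\Sigma:=I-\Lambda^2$. The definition of $M$ gives
\begin{equation}\label{eq:M}
 iM^*=L\Lambda-U_\infty L,\qquad MU_\infty+\Lambda M=-i\Sigma L^* .
\end{equation}
Combining these with \eqref{eq:CM}, we find
\[
 MM^*=-i(ML\Lambda+\Lambda ML+i\Sigma L^*L)=i(A\Sigma-\Sigma A^*).
\]
For real $x$, we therefore have
\[
 G^*L^*LG=i(G-G^*),\quad GMLG=G\Lambda-\Lambda G,\quad GMM^*G^*=i(G\Sigma-\Sigma G^*).
\]
These identities express $Y^*Y$, $Y^2$, and $YY^*$ linearly in $G$ and $G^*$. They give $U^2-I=Z+Z^*$, where
\[
 Z=(U_\infty L-L\Lambda+iM^*)GM+LG(MU_\infty+\Lambda M+i\Sigma L^*)=0
\]
by \eqref{eq:M}. So $U$ is a Hermitian involution. Its trace is an integer, is continuous in $x$, and vanishes at infinity. Hence $U$ is the matrix of a map $u_y\in\cE$.

By \eqref{eq:CM} and (i), the poles of $G$ lie in the open lower half-plane. Integrating $\Phi^*\Phi=i(G-G^*)$ shows that the columns of $\Phi$ are orthonormal. The identities above also give $U\Phi=\Phi\Lambda-iM^*G^*$, so $T_{u_y}\Phi=\Phi\Lambda$. Finally, the span of the columns is $X$-invariant and contains the columns of $Y=Y_{u_y}$. It is therefore all of $\cK_{u_y}$.
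\end{proof}

\subsubsection*{Lyapunov Functional}

For rational $u\in\cE$, define
\begin{equation}\label{eq:LN}
 \cL_*[u]:=\inf\Big\{\sum_{j\le N}\big(|v_j'-v_j|^2+|\gamma_j'-\gamma_j|^2\big)+\sum_{j>N}\big(1-v_j'^2+|M_j'|^2\big)\Big\}.
\end{equation}
Here $v_j'$ are the diagonal entries of $\Lambda'$, and $M'_j=i\gamma_j'^*(v_j'-U_\infty)$ is the $j$-th row of $M'$. The infimum runs over all ordered orthonormal eigenbases $(\varphi_j')$ of $\cK_u$. We put $\cL_*[u]=\infty$ if $\dim\cK_u<N$. The second sum in \eqref{eq:LN} is the part of $[u]^2+\|Y_u\|^2$ that is not carried by the first $N$ eigenfunctions.

\begin{lemma}\label{lem:consN}
$\cL_*$ is constant along rational solutions.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:GL}, $\cU(t)$ maps the orthonormal eigenbases of $\cK_{u_0}$ bijectively to those of $\cK_{u(t)}$, with the same eigenvalues. The formula for $\cU(t)$ shows that $\ell\,\cU(t)g=\ell g$.
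\end{proof}

\subsection{Stability of Multi-Solitons}

With $\mathsf N=\{u_y:y\in\R^N\}$, Theorem \ref{thmB} reduces to the following comparison.

\begin{proposition}\label{prop:multi}
There are $\delta_0,c,C>0$ such that
\[
 c\dist(u,\mathsf N)^2\le\cL_*[u]\le C\dist(u,\mathsf N)^2
\]
for every rational $u\in\cE$ with $\min\{\cL_*[u],\dist(u,\mathsf N)\}\le\delta_0$.
\end{proposition}

\begin{proof}
We prove the upper bound when the distance is small, and the lower bound when $\cL_*$ is small. Together these imply the proposition. All constants are independent of $y$, by Lemma \ref{lem:family}. In this proof, $\Phi'$ and $L'$ denote only the first $N$ columns, and $\varphi_{j,y}$ is the $j$-th column of $\Phi_y$.

\emph{Upper bound.}
Let $\eps:=\|u-u_y\|_{H^{1/2}}$ be small. The functions $\varphi_{j,y}$ are uniformly bounded, so $\|(T_u-v_j)\varphi_{j,y}\|\le C\eps$. Hence $T_u$ has distinct eigenvalues $v_j'=v_j+O(\eps)$ for $j\le N$.

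The operator $\Gamma_u$ lies within Hilbert--Schmidt distance $\eps$ of an operator of rank $N$. Apart from the $N$ largest, its squared singular values thus have sum at most $\eps^2$. The numbers $1-v_j'^2$ with $j\le N$ exceed $\eps^2$, so they are the $N$ largest, and
\[
 \sum_{j>N}(1-v_j'^2)\le\eps^2 .
\]
In particular, each $v_j'$ with $j\le N$ is simple and is separated from the rest of the spectrum by a fixed gap. For suitable phases, the spectral theorem gives $\|\Phi'-\Phi_y\|\le C\eps$.

By Lemma \ref{lem:matrix}, $M_j'=\frac1{2\pi}\int\varphi_j'^*Y_u=M_j+O(\eps)$ for $j\le N$. Since $v_j-U_\infty$ is invertible, $\gamma_j'=\gamma_j+O(\eps)$. Finally,
\[
 \sum_{j>N}|M_j'|^2\le\|Y_u-\Phi'M\|^2\le C\eps^2 .
\]
Thus $\cL_*[u]\le C\eps^2$.

\emph{Lower bound.}
Take an eigenbasis for which the expression in \eqref{eq:LN} has a small value $\eps^2$. For $j\le N$ and $k\ne j$, the relations \eqref{eq:CM} for $u$ give
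\[
 A'_{kj}=\frac{M_k'\gamma_j'}{v_j'-v_k'},\qquad \im A'_{jj}=-\tfrac12|\gamma_j'|^2 .
\]
The denominators are bounded away from zero, because $1-v_k'^2\le\eps^2$ for $k>N$. Put $y_j:=\re(A'_{jj}-A_{jj})$. Then $A'_{kj}=(A_y)_{kj}+O(\eps)$ for $j,k\le N$, and $\sum_{k>N}|A'_{kj}|^2\le C\eps^2$ for $j\le N$. Therefore
\[
 x\Phi'-L'=X\Phi'=\Phi'A_y+r,\qquad\|r\|\le C\eps .
\]
This means that $\Phi'-\Phi_y=(L'-L+r)G_y$. Lemma \ref{lem:family}\,(i) gives $\|\Phi'-\Phi_y\|\le C\eps$. Since $\|Y_u-\Phi'M\|\le C\eps$, we obtain $\|u-u_y\|\le C\eps$.

To estimate the seminorm, let $P_y$ and $P'$ be the orthogonal projections onto the spans of the columns of $\Phi_y$ and $\Phi'$. Since $\Gamma_{u_y}^*=\Gamma_{u_y}^*P_y$,
\[
 \Gamma_{u-u_y}^*=\Gamma_{u-u_y}^*P_y+\Gamma_u^*(I-P')+\Gamma_u^*(P'-P_y).
\]
The Hilbert--Schmidt norms of the three terms are bounded by
\[
 C\|\Phi_y\|_{L^\infty}\|u-u_y\|,\qquad\Big(\sum_{j>N}(1-v_j'^2)\Big)^{1/2},\qquad2\|\Phi'-\Phi_y\|,
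\]
respectively. Hence $[u-u_y]\le C\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $u_0$ be rational. If $\delta$ is small, then $\cL_*[u(t)]=\cL_*[u_0]\le\delta_0$ for all $t$, by Proposition \ref{prop:multi} and Lemma \ref{lem:consN}. The proposition thus applies at every time and gives both inequalities.

A general $u_0$ is a limit of rational maps in $\Sph+H^{1/2}$. After rotations that tend to the identity, these maps have the limit $U_\infty$. The inequalities pass to the limit at each fixed time, by the continuity of the flow in Theorem \ref{thm:GL}.
\end{proof}

\section{Application}\label{sec:appl}

The functional $\cF$ still carries information when $m\ge2$, because it bounds the error in the traveling wave equation. We use this to show that the time in Theorem \ref{thm:unstable} cannot be replaced by $o(1/\eps)$. Again $\Omega=\R$ or $\T$.

\begin{lemma}\label{lem:residual}
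For rational $u\in\cE$ and bounded rational $\psi:\Omega\to\R^3$,
\[
 \big|\langle u\times|D|u+v\partial_xu,\psi\rangle\big|\le\cF[u]^{1/2}[\psi].
\]
\end{lemma}

\begin{proof}
Under a conformal change of variable, both $|D|u$ and $\partial_xu$ are multiplied by the Jacobian. Both sides are thus conformally invariant, and we may take $\Omega=\T$. The map $h:=u\times|D|u+v\partial_xu$ has mean zero, and its matrix is $H=-\frac i2[U,|D|U]+v\partial_xU$.

Let $n\ge1$. Since $U^2=I$, we have $\sum_l\hat U_{n-l}\hat U_l=0$. Hence
\begin{align*}
 i\hat H_n&=\frac12\sum_{l\in\mathbb Z}\big(|l|-|n-l|+n\big)\hat U_{n-l}\hat U_l-vn\hat U_n\\
 &=\sum_{l\ge1}\min(l,n)\hat U_{n-l}\hat U_l-vn\hat U_n
 =\sum_{j+k+1=n}\big((T_u-v)\Gamma_u\big)_{jk}.
\end{align*}
The last sum has $n$ terms. With the Frobenius norm on matrices, the Cauchy--Schwarz inequality gives
\[
 \sum_{n\ne0}\frac{|\hat h_n|^2}{|n|}=\sum_{n\ge1}\frac{|\hat H_n|^2}n\le\cF[u],
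\]
and the lemma follows by duality.
\end{proof}

\begin{proposition}\label{prop:time}
Let $q=q_{v,B}$ have any degree. If $u_0\in\cE$ and $\eps:=\|u_0-q\|_{H^{1/2}}<\infty$, then
\[
 [u(t)-q(\cdot-vt)]^2\le\eps^2+C\eps|t|,\qquad t\in\R,
\]
where $C$ depends only on $q$.
\end{proposition}

\begin{proof}
As in the proof of Theorem \ref{thmB}, we may assume that $u_0$ is rational. Write $q_t:=q(\cdot-vt)$. The function $|D|q_t$ is rational, and it is $O(x^{-2})$ on $\R$. Since $[u(t)]$ and $[q_t]$ are constant,
\[
 \frac d{dt}[u-q_t]^2=-2\frac d{dt}\langle u,|D|q_t\rangle=-2\big\langle u\times|D|u+v\partial_xu,\,|D|q_t\big\rangle .
\]
By Lemmas \ref{lem:residual} and \ref{lem:cons}, the right side has modulus at most $2\cF[u_0]^{1/2}[\,|D|q\,]$. Lemma \ref{lem:F} gives $\cF[u_0]^{1/2}\le C\eps$, and we integrate in time.
\end{proof}

\end{document}
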